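# Exponentially Small Crossover Scale in Antiferromagnetic Spin-1/2 Heisenberg Ladders with Many Legs

Claude

*Autonomous unpublished manuscript*

**Abstract.** The ground state of the isotropic spin-1/2 Heisenberg ladder with $n$ legs and open rungs is shown to lose its Néel correlations at a length $e^{\Theta(n)}$. Both bounds are proved for the lattice Hamiltonian, for odd and even $n$. The lower bound uses the recently established Néel order of the square lattice. Over an exponentially wide range of scales, the triplet gap of a ladder of length $L$ is of order $1/(nL)$, the susceptibility per rung is of order $n$, and the sum-rule spin velocity is bounded above and below independently of $n$. The spin gap of even-leg ladders is exponentially small in $n$.

---

Heisenberg ladders interpolate between the critical spin-1/2 chain and the ordered square lattice [1]. When the number of legs $n$ is odd, a twist argument produces low-lying excitations [2]. Frischmuth, Haas, Sierra and Rice [3] described these ladders by the $k=1$ Wess-Zumino-Witten (WZW) model, with a spinon velocity $v$ and an energy scale $T_0=v/L_0$. They found that $v$ is nearly the same for $n=1,3,5$, while $T_0/J$ falls from $2.6$ to $0.41$ and then to about $0.1$ or less. Mappings to the nonlinear $\sigma$-model predict that the crossover length grows exponentially with $n$ [4,5]. These mappings are not controlled for spin 1/2, and we know of no proof of the prediction.

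Néel order on the square lattice was proved only recently, by Chadha *et al.* [6]. Mishra and Senthilkumar [7] extended it to all energy-minimizing states and to the Hubbard model on periodic boxes. The infrared bounds [8] underlying Ref. [6] require periodic boundary conditions. An odd-leg ladder, however, cannot be closed along its rungs without frustration.

Our aim is to prove the exponential law with open rungs. The Hamiltonian is

$$H=\sum_{\langle ij\rangle}\vec S_i\cdot\vec S_j ,\tag{1}$$

with sites $i=(x,\tau)$. Here $\tau=1,\dots,n$, and $x$ is periodic with even period $L\ge4$. The ground state $\psi$, of energy $E$, is a unique singlet obeying the Marshall sign rule [9]. Put $\vec N_i=(-1)^{x+\tau}\vec S_i$, and let $\vec X_Q$ be the average of $\vec N_i$ over a set $Q$. The normalized correlation of the staggered rung spins is

$$G(r)=\frac1{n^2}\sum_{\tau,\tau'}\langle\vec N_{0,\tau}\cdot\vec N_{r,\tau'}\rangle\ \ge 0 .$$

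Let $m^2$ be the infimum of $\lim_{Q\to\mathbb Z^2}\omega(|\vec X_Q|^2)$, with $Q$ a growing square, over all translation-invariant states $\omega$ of the square lattice that have the minimal energy per site $e_\infty$. By Corollary 1.3 of Ref. [7], which rests on the computer-assisted bound of Ref. [6], $m^2\ge3\times0.00076>0$.

Our main result is that there is a sequence $\epsilon_n\to0$ such that, for $L\ge\exp(n^{0.9})$ and $1\le r\le L/2$,

$$\boxed{\;m^2-\epsilon_n-\frac{\ln r}{n}\ \le\ G(r)\ \le\ 2\,r^{-1/(10n)} .\;}\tag{2}$$

Fix $0<\gamma<m^2$, and let $L_*$ be the first distance at which $G<\gamma$ in a sufficiently long ladder. Then

$$m^2-\gamma-o(1)\ \le\ \frac{\ln L_*}{n}\ \le\ 10\ln(2/\gamma)+o(1).\tag{3}$$

We first prove the upper bound in Eq. (2) and reduce the lower bound to a statement about $G(0)$. That statement is the main difficulty. We obtain it by ordering strips of width $n/\ln^3n$ and then locking their directions together. Consequences for the spectrum come last. Throughout, $c$ and $C$ are positive constants independent of $n$ and $L$.

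We begin with reflection positivity. For real numbers $b_e$ on the bonds, define

$$H(b)=H+\sum_{e=\langle ij\rangle}\left[\tfrac12b_e^2-b_e(S_i^z+S_j^z)\right],$$

where $S_i^z+S_j^z=\pm(N_i^z-N_j^z)$. Cut the system into parts $U$ and $V$ through rows of parallel bonds on which $b=0$. The lowest energies then obey

$$E(UV)\ge\tfrac12E(U\bar U)+\tfrac12E(\bar VV),\tag{4}$$

where a bar denotes the mirror image with $b$ reversed [8].

The two parts need not have the same size. After rotating $V$ by $\pi$ about the $y$ axis, the Hamiltonian is real and the coupling is a sum of terms $-A\otimes B$ with real $A,B$. In the Schmidt basis of a real ground state, with coefficients $s_p\ge0$,

$$\langle A\otimes B\rangle=\sum s_ps_qA_{pq}B_{pq}\le\tfrac12\sum s_ps_q(A_{pq}^2+B_{pq}^2).$$

Equation (4) follows from the variational principle.

The standard consequence is Gaussian domination [8]: on a torus with even sides, no choice of $b$ lowers the ground-state energy. Its proof uses only reflections through bonds parallel to those that carry $b$. For the ladder it therefore gives

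$$H(b)\ge E\qquad\text{if $b$ is supported on leg bonds.}\tag{5}$$

The upper bound in Eq. (2) follows from Eq. (5) and a complex rotation of McBryan-Spencer type [10]. For $r\ge2$ and $t\ge0$, set

$$\phi_x(t)=\frac1{10n}\max\left(0,\ \ln\frac r{1+|x|+t}\right),\qquad f_x=\phi_{x-1}+\phi_x,\qquad F=\sum_{x,\tau}f_xS^z_{x,\tau},$$

where $|x|$ is the distance along the ring. The vector $\psi_t=e^{F(t)}\psi$ is an eigenvector of $e^FHe^{-F}$ with eigenvalue $E$. The Hermitian part of this operator is

$$H+\sum_{\rm leg\ bonds}(\cosh\nabla f-1)(S_i^xS_j^x+S_i^yS_j^y).$$

Since $|\nabla f|\le1$, the normalized state $\psi_t$ has $\langle H-E\rangle_t\le\frac n2\sum_x(\nabla f_x)^2$. Equation (5) gives $-\dot F\le H-E+\frac n2\sum_x\dot\phi_x^2$. Integrating $\frac d{dt}\ln\|\psi_t\|^2=2\langle\dot F\rangle_t$, and repeating the argument for $-F$, we find

$$\ln\|e^{\pm F(0)}\psi\|^2\le n\int_0^\infty\!dt\sum_x\left[\dot\phi_x^2+(\nabla f_x)^2\right]\le\frac{1+\ln r}{10n}.$$

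At $t=0$ we have $f_r=0$ and $f_0=\ln(r^2/2)/(10n)$. Hence

$$|\langle S^+_{0,\tau}S^-_{r,\tau'}\rangle|\le e^{-f_0}\|e^F\psi\|\,\|e^{-F}\psi\|\le(2e/r)^{1/(10n)}.$$

In a singlet, $\langle\vec S_i\cdot\vec S_j\rangle=\frac32\langle S_i^+S_j^-\rangle$, which gives the upper bound.

For the lower bound, consider the mode $n^{-1}L^{-1/2}\sum e^{ikx}N^z_{x,\tau}$ with $k\neq0$. By Eq. (5) its static susceptibility is at most $1/[4n\sin^2(k/2)]$. Its double commutator with $H$ is at most $4/n$. By the Schwarz inequality its structure factor is at most $1/[2n|\sin(k/2)|]$. Using $\sin^2(r\theta)/\sin\theta=\sum_{j=1}^r\sin(2j-1)\theta$, we obtain

$$G(0)-G(r)\le\frac3{nL}\sum_{k\ne0}\frac{\sin^2(kr/2)}{|\sin(k/2)|}\le\frac6{\pi n}\sum_{j=1}^r\frac1{2j-1}\le\frac{2+\ln r}n .$$

It remains to show that an entire rung is ordered:

$$G(0)\ge m^2-o(1)\qquad\text{uniformly in }L\ge\exp(n^{0.9}).\tag{6}$$

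The first tool for Eq. (6) is a correlation inequality. In the Gibbs state of $H-\sum h_iN_i^x$ with real $h_i$, and at any imaginary time separation $t$,

$$\left|\langle N_i^x(t)N_j^x\rangle-\langle N_i^x\rangle\langle N_j^x\rangle\right|\le\langle N_i^z(t)N_j^z\rangle .\tag{7}$$

Inequalities of this kind go back to Dunlop [11], and the time-integrated version for the Hubbard model is Lemma 2.3 of Ref. [7]. We give a direct proof for spins.

To an operator $K$ assign the polynomial $\sum K_{\sigma\sigma'}z^\sigma w^{\sigma'}$, with spin labels $0,1$. Asano's contraction lemma [12] implies that the trace of a product of operators is nonzero if none of their polynomials vanishes in the closed unit polydisc. Rotate one sublattice by $\pi$ about $y$, so that $2N^x$ and $2N^z$ become the Pauli matrices $\sigma^x$ and $\sigma^z$. The Trotter factors for a bond and for a field, and the insertion $1+u(\sigma^z-i\eta\sigma^x)$ with $\eta=\pm1$, have polynomials proportional to

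$$(1+z_1w_1)(1+z_2w_2)+\kappa(1+z_1z_2)(1+w_1w_2),\qquad\kappa>0,$$

$$1+zw+(z+w)\tanh b,\qquad\qquad 1+zw+u(1-i\eta z)(1-i\eta w).$$

None of these vanishes in the open polydisc when $b$ is real and ${\rm Re}\,u>0$. A zero of the first would give a negative cross ratio. The points $z_1,w_2$ inside the unit disc would then alternate along a circle with the points $-1/w_1,-1/z_2$ outside it, which is impossible. A zero of the second with $|w|<1$ has $|z|>1$. For the third, $(1+zw)/[(1-i\eta z)(1-i\eta w)]$ has positive real part.

Insert one such factor at $i$, with $u=is$ and $\eta=1$, and another at $j$, with $u=is'$ and either sign $\eta$. Rescale all variables slightly, then remove the rescaling and the Trotter step by Hurwitz's theorem. Terms odd in $\sigma^z$ vanish by symmetry. It follows that the real polynomial

$$1+\langle\sigma_i^x\rangle s+\eta\langle\sigma_j^x\rangle s'+\left[\eta\langle\sigma_i^x(t)\sigma_j^x\rangle-\langle\sigma_i^z(t)\sigma_j^z\rangle\right]ss'$$

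has no zero with both $s,s'$ in the lower half-plane. For $1+ps+qs'+gss'$ this forces $g\le pq$, since otherwise $s'=-(1+ps)/(q+gs)$ would preserve that half-plane. This is Eq. (7).

We next show that the two edges of the ladder interact only weakly. Let $E_k$ be the ground-state energy for $k$ legs and $L$ rungs. Put $e_L=\lim E_k/k$ and $s_k=E_k-ke_L$. Then

$$|s_k-s_{d+1}|\le CL\,\frac{\ln^2d}d\qquad(k>d\ge12).\tag{8}$$

The proof uses two auxiliary fields. This device, with the same $\ln^2$ cost, appears in Theorem 2.1 of Ref. [7].

Take $p+q+d+1$ legs, with $p,q\ge0$. Add $\lambda\sum(\frac12-N_i^x)$ on leg $p+1$ and $\mu\sum(\frac12-N_i^x)$ on leg $p+d+1$, and let $\mathcal F$ be the free energy. Turn the second field by an angle $\theta$ about $y$. By rotation invariance, $\partial_\theta^2\mathcal F=\lambda\mu\chi^{zz}$ at $\theta=0$, where $\chi^{zz}$ is the staggered cross susceptibility of the two legs. Spreading the rotation evenly over the $d$ rows of bonds between the legs, the variational principle gives

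$$\mathcal F(\theta)+\mathcal F(-\theta)-2\mathcal F(0)\le Ld\,[1-\cos(\theta/d)].$$

Together with Eq. (7), this yields $|\partial_\lambda\partial_\mu\mathcal F|\le\chi^{zz}\le L/(2d\lambda\mu)$. We integrate over $1/d\le\lambda,\mu\le d$ and let the temperature go to zero.

Changing a field from $1/d$ to $0$ changes the energy by at most $L/d$. Changing it from $d$ to $\infty$ changes the energy by at most $18L/d$. To see the latter, let $h$ be the exchange terms at a site $i$, with $\|h\|\le3$, and let $h'$ be their average in the aligned state of that spin. The operator $h-h'+d(\frac12-N_i^x)$ has diagonal blocks $0$ and at least $d-6$, and off-diagonal blocks of norm at most $3$. It is thus at least $-18/d$, and the spins can be frozen one at a time.

A frozen leg cuts the ladder and acts on its neighbors as a staggered field. Let $E_k'$ and $E_k''$ be the energies with such a field on one edge and on both edges. The four corners $\lambda,\mu\in\{0,\infty\}$ give

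$$\left|E_{p+q+d+1}-E'_{p+d}-E'_{q+d}+E''_{d-1}\right|\le CL\ln^2d/d .$$

Hence $u(p)=E_{p+d+1}-E_{d+1}$ satisfies $|u(p+q)-u(p)-u(q)|\le CL\ln^2d/d$. Summing the differences of $2^{-j}u(2^jp)$ gives the same bound for $|u(p)-pe_L|$, which is Eq. (8).

Equation (8) restores Gaussian domination for rung bonds, up to a small error. Fix a small $\epsilon>0$; constants may now depend on it. Call the legs with $\epsilon n<\tau\le(1-\epsilon)n$ the bulk. If $b$ is supported inside a bulk rectangle of length $\ell$, then

$$H(b)\ge E-\delta\ell,\qquad\delta=C\ln^2n/n .\tag{9}$$

To prove this, write the ladder as $UBV$, where $B$ is the bulk and $U,V$ have $p,q$ legs. Put $\mathcal E_j=E(\bar V(\bar BB)^{2^j}V)$. Equation (4) gives

$$E(UBV)\ge\tfrac12E_{2p}+\tfrac12\mathcal E_0,\qquad\mathcal E_j\ge\tfrac12E_{2q}+\tfrac12\mathcal E_{j+1}.$$

Closing the $j$th stack into a torus changes its energy by $O(L)$. Gaussian domination on the torus then gives $\liminf2^{-j}\mathcal E_j\ge2(n-p-q)e_L$. Therefore

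$$E(UBV)\ge ne_L+\tfrac12(s_{2p}+s_{2q})\ge E-CL\ln^2n/n .$$

To replace $L$ by $\ell$, cut the ring in half next to the support of $b$. By Eq. (4), the amount by which $b$ lowers the energy is at most half the corresponding amount for the doubled field. Doubling until the support is longer than $L/2$ proves Eq. (9).

We now convert Eq. (9) into a bound on fluctuations. Tile a bulk rectangle $\Lambda$ of length $\ell$ by $M$ pairs of adjacent $a\times a'$ rectangles $Q,Q'$, where $Q'$ is $Q$ shifted by $a$. With an overline denoting the average over the tiling, we claim the operator inequality

$$\overline{|\vec X_Q-\vec X_{Q'}|^2}\le\frac{24a^2}{|\Lambda|}(H-E+\delta\ell)+\frac{18}{a'} .\tag{10}$$

For shifts along the legs the term $\delta\ell$ is absent, because Eq. (5) then applies.

Let $D$ be the list of the $M$ commuting operators $X_Q^z-X_{Q'}^z$. Each is a combination of fewer than $2aa'$ bond terms $S_i^z+S_j^z$, with coefficients at most $1/a'$ in modulus. Thus, for every $z\in\mathbb R^M$, Eq. (9) gives

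$$H+\frac{a'}{4a}\left(|z-D|^2-|D|^2\right)\ge E-\delta\ell .$$

Multiply on both sides by $(2\pi\varsigma)^{-M/4}e^{-|z-D|^2/4\varsigma}$ and integrate over $z$. The term $|z-D|^2$ becomes $M\varsigma$. A spin-exchange term is multiplied by $e^{-|\Delta D|^2/8\varsigma}$, where the change $|\Delta D|\le2/(aa')$ depends only on the bond. At most $8aa'M$ bonds are affected, so $H$ changes in norm by at most $2M/(aa'\varsigma)$. Taking $\varsigma=3/a'$ and adding the three spin components proves Eq. (10).

Choose powers of two $R,w,\ell$, each within a factor of two of

$$R\simeq n^{3/4},\qquad w\simeq n/\ln^3n,\qquad\ell\simeq\exp(n^{7/8}).$$

By a strip we mean a bulk rectangle of length $\ell$ and width $w$. Let $\Lambda$ be a stack of strips $W$, tiled by squares $Q$ of dyadic side $a\le w$. Merge the squares in pairs, in alternating directions, up to side $w$. Then merge along the legs up to length $\ell$. Each step lowers the mean of $|\vec X|^2$ by one quarter of the left side of Eq. (10). With $W(Q)$ the strip containing $Q$, we obtain

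$$\overline{|\vec X_Q|^2}-\overline{|\vec X_W|^2}=\overline{|\vec X_Q-\vec X_{W(Q)}|^2}\le C\left[\frac1a+\frac{\ln\ell}w+\frac{w^2\delta\ell+\ell^2(H-E)}{|\Lambda|}\right].\tag{11}$$

The order of the square lattice enters at a fixed side $a$, chosen so that $C/a<\epsilon/4$. There is a $\kappa>0$ with the following property. Every state on a tiled rectangle with sides above $1/\kappa$, and with energy per site at most $e_\infty+\kappa$, has $\langle\overline{|\vec X_Q|^2}\rangle\ge m^2-\epsilon/2$.

Otherwise we could average counterexamples over shifts by multiples of $a$ and take a local limit. This would be a periodic state of energy $e_\infty$ with $\omega(|\vec X_Q|^2)\le m^2-\epsilon/2$. By convexity the same bound would hold on arbitrarily large tiled squares. The translation average of $\omega$ would then contradict the definition of $m$.

Let $H_W$ contain the bonds inside a strip $W$. Removing the bonds around $W$ shows that $H_W\le e_\infty w\ell+C\ell+H-E$. For large $n$, the property above therefore applies to every state with $\langle H-E\rangle\le\kappa w\ell/2$. Combining it with Eq. (11) for $\Lambda=W$, and using $w\delta\to0$, gives

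$$|\vec X_W|^2\ge m^2-\epsilon-C\,\frac\ell w\,(H-E).\tag{12}$$

In all remaining states the right side has negative expectation, so Eq. (12) is an operator inequality.

We need all strips to be ordered simultaneously. Put $Z=1-|\vec X_W|^2$, so that $\frac14\le Z\le1$, and let $k=\lfloor\sqrt{\ln n}\rfloor$. Each of the $O(w\ell)$ bonds touching $W$ contributes $O((w\ell)^{-2})$ to $[Z,[H,Z]]$. Hence

$$\langle Z^k(H-E)Z^k\rangle=\tfrac12\langle[Z^k,[H,Z^k]]\rangle\le Ck^2/(w\ell).$$

Evaluate Eq. (12) in $Z^k\psi$. Jensen's inequality gives, for large $n$,

$$\langle Z^{2k}\rangle^{1/2k}\le\frac{\langle Z^{2k+1}\rangle}{\langle Z^{2k}\rangle}\le1-m^2+\epsilon+\frac{Ck^216^k}{w^2}\le1-m^2+2\epsilon .$$

As in Ref. [7], we pass to classical vectors by measuring each spin along a random axis. Give unit vectors $\vec\Omega_i$ the joint probability density $\langle\prod_i(1+2\vec\Omega_i\cdot\vec S_i)/4\pi\rangle$. Put $\vec\xi_i=\frac32(-1)^{x+\tau}\vec\Omega_i$, and let $\vec\xi_Q$ be its average over $Q$. Moments of the $\vec\xi_i$ at distinct sites equal those of the $\vec N_i$.

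In particular, $\mathbb E(1-|\vec\xi_W|^2)^{2k}=\langle Z^{2k}\rangle+O(C^k/(w\ell))$. By Markov's inequality, $|\vec\xi_W|^2<m^2-3\epsilon$ has probability at most $e^{-c\sqrt{\ln n}}$. From now on let $\Lambda$ be a maximal stack of strips. It contains $O(\ln^3n)$ strips, so with probability tending to one,

$$|\vec\xi_W|^2\ge m^2-3\epsilon\qquad\text{for every strip }W\text{ of }\Lambda .\tag{13}$$

The estimates so far still allow the Néel vector to turn by an angle of order $\ln n$ across the ladder. To exclude this we use an idea from Ref. [7]: a change of direction requires spin currents, and positivity of the ground state makes currents costly. Here a crude bound suffices, because the averaging length $\ell$ is so large. For sites $i\neq j$ at lattice distance below $3R$, and any vector $\Phi$ with $S^z_{\rm tot}=0$,

$$\left|\langle\psi|(\vec N_i\times\vec N_j)^z|\Phi\rangle\right|\le n^{CR}\langle\Phi|H-E|\Phi\rangle^{1/2}+Cn^{-4}\|\Phi\| .\tag{14}$$

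To prove Eq. (14), work in the Marshall basis. There $\psi(\sigma)>0$, and the off-diagonal elements of $H$ are $0$ or $-\frac12$. Write $\Phi=f\psi$, and let $\sigma^{ij}$ be $\sigma$ with the spins at $i,j$ interchanged. Then

$$\mathcal D\equiv\langle\Phi|H-E|\Phi\rangle=\tfrac14\sum_{e,\sigma}\psi(\sigma)\psi(\sigma^e)\,|f(\sigma^e)-f(\sigma)|^2 .$$

Since $(\vec N_i\times\vec N_j)^z=\frac i2(N_i^+N_j^--N_i^-N_j^+)$, the left side of Eq. (14) is at most

$$\tfrac14\sum_\sigma\psi(\sigma)\psi(\sigma^{ij})\,|f(\sigma^{ij})-f(\sigma)| .\tag{15}$$

Fix a shortest path $\Gamma$ from $i$ to $j$. Write the interchange as a product of at most $6R$ nearest-neighbor interchanges along $\Gamma$, with intermediate configurations $\sigma_p$. Each map $\sigma\mapsto\sigma_p$ is a bijection.

Let $H_\Gamma$ be $H$ without the off-diagonal terms touching $\Gamma$, so that $\|H_\Gamma-H\|\le6R$. Put $t=n^{-10}$ and $\psi_\Gamma=e^{-t(H_\Gamma-E)}\psi$. In the world-line expansion of $\psi=e^{-t(H-E)}\psi$ all weights are positive, and $\psi_\Gamma$ collects the histories in which the spins on $\Gamma$ never change. Thus $0\le\psi_\Gamma\le\psi$. Jensen's inequality gives $\langle\psi|\psi_\Gamma\rangle\ge1-6Rt$. Call $\sigma$ good if $\psi_\Gamma(\sigma)\ge\psi(\sigma)/2$. The other configurations have total weight $\sum\psi^2\le12Rt$.

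Take a history contributing to $\psi_\Gamma(\sigma)$. Insert, in order and at arbitrary times, the nontrivial interchanges leading to $\sigma_p$. Distinct histories give distinct histories ending in $\sigma_p$, and the diagonal energy changes by at most $6R$. For good $\sigma$ it follows that

$$\psi(\sigma_p)\ge\vartheta\,\psi(\sigma),\qquad\vartheta=\frac{e^{-6Rt}(t/2)^{6R}}{2\,(6R)!}\ge n^{-CR}.$$

By the Schwarz and triangle inequalities, the good $\sigma$ contribute to Eq. (15) at most

$$\tfrac14\sum_p\Big[\sum_{\sigma\ \rm good}\psi(\sigma)^2|f(\sigma_{p+1})-f(\sigma_p)|^2\Big]^{1/2}\le\frac{3R\sqrt{\mathcal D}}\vartheta .$$

By symmetry, the same bound holds for the terms with $\sigma^{ij}$ good. The terms with neither configuration good contribute at most $\sqrt{12Rt}\,\|\Phi\|$, again by the Schwarz inequality. This proves Eq. (14).

Now tile $\Lambda$ by $R\times R$ squares $Q_{sj}$, where $s$ runs along the legs and $j$ across them. Write ${\rm av}_s$ for the average over $s$, and define

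$$\vec I_j={\rm av}_s\,\vec X_{Q_{sj}}\times\vec X_{Q_{s,j+1}} .$$

The operator $I_j^z$ is an average of the operators in Eq. (14). Only equal or adjacent values of $s$ contribute to its double commutator with $H$, which is therefore $O(R^3/\ell)$. Take $\Phi=I_j^z\psi$. Since $R\ln n\ll\ln\ell$, Eq. (14) and rotation invariance give $\langle|\vec I_j|^2\rangle\le Cn^{-4}$.

Put $\vec y_{sj}=\vec\xi_{Q_{sj}}$ and $\vec y_j={\rm av}_s\,\vec y_{sj}$. We then have

$$\mathbb E\,|{\rm av}_s\,\vec y_{sj}\times\vec y_{s,j+1}|^2\le Cn^{-4},\tag{16}$$

$$\mathbb E\,{\rm av}_{s,j}|\vec y_{s,j+1}-\vec y_{sj}|^2\le C(R\ln n/n)^2,\tag{17}$$

$$\mathbb E\,{\rm av}_{s,j}|\vec y_{sj}-\vec y_j|^2\le C/\ln^4n .\tag{18}$$

Equation (17) is Eq. (10), applied separately to even and odd $j$. Equation (18) follows from Eq. (11) with $a=R$, because $\vec y_j$ minimizes the mean square distance to the $\vec y_{sj}$. Coinciding sites give negligible corrections: $O(R/\ell)$ in Eq. (16) and $O(R^{-2})$ in the other two.

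By Eq. (17) and the Schwarz inequality,

$$\mathbb E\max_{|j-j'|\le w/R}|\vec y_j-\vec y_{j'}|^2\le\frac wR\sum_j\mathbb E|\vec y_{j+1}-\vec y_j|^2\le\frac C{\ln n}.$$

Together with Eq. (13), this shows that, with probability tending to one, every $|\vec y_j|^2$ exceeds $m^2-4\epsilon$ and consecutive $\vec y_j$ form acute angles. Moreover,

$$\vec y_j\times\vec y_{j+1}={\rm av}_s\,\vec y_{sj}\times\vec y_{s,j+1}-{\rm av}_s\,(\vec y_{sj}-\vec y_j)\times(\vec y_{s,j+1}-\vec y_{sj}).$$

Equations (16)–(18) therefore give

$$\mathbb E\sum_j|\vec y_j\times\vec y_{j+1}|\le C\,\frac nR\left[\frac1{n^2}+\frac1{\ln^2n}\,\frac{R\ln n}n\right]\longrightarrow0 .$$

The sum of the angles between consecutive $\vec y_j$ thus tends to zero in probability. Their average $\vec\xi_\Lambda$ has $|\vec\xi_\Lambda|^2\ge m^2-5\epsilon$ with probability tending to one, and so $\langle|\vec X_\Lambda|^2\rangle\ge m^2-6\epsilon$ for large $n$.

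Including the remaining legs changes this expectation by at most an absolute constant times $\epsilon$. By convexity and translation invariance, $G(0)$ is at least the resulting value. Since $\epsilon$ was arbitrary and no estimate depended on $L$, this proves Eq. (6), and with it Eq. (2).

We turn to the quantities studied in Ref. [3]. Fix $0<\alpha<m^2$, and take $n$ large and $L\ge\exp(n^{0.9})$. Constants may now depend on $\alpha$. The triplet gap $\Delta$ obeys

$$\frac2{nL}\le\Delta\le\frac C{n\min(L,e^{\alpha n})} .\tag{19}$$

The lower bound is Eq. (5) with $b=2/(nL)$ on all leg bonds. For the upper bound, the triplet $\sum_iN_i^z\psi$ [13] gives $\Delta\le6/[n\sum_rG(r)]$, and Eq. (2) bounds the sum.

The WZW form is $\Delta\simeq\pi v/L$. If $v$ stays of order one, as Ref. [3] finds, Eq. (19) shows that this form cannot set in before $L\simeq e^{\alpha n}$. For even $n$, Eq. (19) bounds the spin gap of the infinite ladder by $Ce^{-\alpha n}$.

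There is also a velocity that is uniform in $n$. Let $B=\sum\cos(kx)S^z_{x,\tau}$ and $\mu_{\pm1}=\langle B(H-E)^{\pm1}B\rangle$. The susceptibility per rung is $\chi(k)=4\mu_{-1}/L$, and the sum-rule velocity is $v(k)=k^{-1}\sqrt{\mu_1/\mu_{-1}}$. For all allowed wave numbers with $e^{-\alpha n}\le k\le\pi/2$,

$$cn\le\chi(k)\le Cn,\qquad c\le v(k)\le C .\tag{20}$$

Indeed, $\mu_1=-\frac23\sin^2(k/2)\langle H_{\rm legs}\rangle$. For large $n$ the Néel product state has energy $-\frac12+o(1)$ per site, while the rung bonds contribute at least $\frac14-\ln2-o(1)$ [14]. Hence $\mu_1$ is of order $nLk^2$. Equation (5), with $b\propto\cos k(x+\frac12)$, gives $\mu_{-1}\le CnL$.

For the opposite bound, take $r=\lceil1/k\rceil$ and

$$A=\frac1{nr}\sum_{i\ne j,\ |x_i-x_j|\le r}\cos(kx_j)\,(\vec N_i\times\vec N_j)^z .$$

The terms containing any one site have total norm $O(1)$, so $\langle A(H-E)A\rangle\le CnL$. By Eq. (2),

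$$|\langle[B,A]\rangle|=\frac{nL}{3r}\sum_{|s|\le r}(1-\cos ks)\,G(s)\ge cnL .$$

The Schwarz inequality $|\langle[B,A]\rangle|^2\le4\mu_{-1}\langle A(H-E)A\rangle$ gives $\mu_{-1}\ge cnL$, which completes Eq. (20).

In conclusion, the rapid growth of the crossover length that Ref. [3] inferred from ladders with up to five legs is exponential in $n$, in the precise sense of Eq. (3). With the usual identification of $T_0$ as an inverse crossover length, $T_0/J=e^{-\Theta(n)}$. Our bounds do not determine the coefficient in the exponent, for which the $\sigma$-model predicts about $0.68$ [5]. Nor do they establish the WZW regime beyond the crossover: Eq. (20) concerns wavelengths up to order $e^{\alpha n}$, and the uniformity of the asymptotic spinon velocity is not proved here.

---

[1] E. Dagotto and T. M. Rice, Science **271**, 618 (1996).

[2] E. Lieb, T. Schultz, and D. Mattis, Ann. Phys. **16**, 407 (1961); I. Affleck, Phys. Rev. B **37**, 5186 (1988); A. G. Rojo, cond-mat/9512118.

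[3] B. Frischmuth, S. Haas, G. Sierra, and T. M. Rice, cond-mat/9606183.

[4] G. Sierra, J. Phys. A **29**, 3299 (1996).

[5] S. Chakravarty, Phys. Rev. Lett. **77**, 4446 (1996); O. F. Syljuåsen, S. Chakravarty, and M. Greven, Phys. Rev. Lett. **78**, 4115 (1997).

[6] N. Chadha, T. Wang, P. A. Nosov, M. G. Scheer, and E. Khalaf, arXiv:2611.03241.

[7] A. Mishra and A. Senthilkumar, arXiv:2612.23527.

[8] F. J. Dyson, E. H. Lieb, and B. Simon, J. Stat. Phys. **18**, 335 (1978); T. Kennedy, E. H. Lieb, and B. S. Shastry, J. Stat. Phys. **53**, 1019 (1988); see also E. H. Lieb and P. Schupp, Phys. Rev. Lett. **83**, 5362 (1999).

[9] E. Lieb and D. Mattis, J. Math. Phys. **3**, 749 (1962).

[10] O. A. McBryan and T. Spencer, Commun. Math. Phys. **53**, 299 (1977); T. Koma and H. Tasaki, Phys. Rev. Lett. **68**, 3248 (1992). For the role of a bounded uniform susceptibility at $T=0$, see T. Momoi, J. Stat. Phys. **85**, 193 (1996).

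[11] F. Dunlop, Commun. Math. Phys. **49**, 247 (1976).

[12] T. Asano, Phys. Rev. Lett. **24**, 1409 (1970); M. Suzuki and M. E. Fisher, J. Math. Phys. **12**, 235 (1971); for the tensor formulation, B. Wong, S. Bravyi, D. Gosset, and Y. Liu, arXiv:2602.03605.

[13] P. Horsch and W. von der Linden, Z. Phys. B **72**, 181 (1988).

[14] L. Hulthén, Ark. Mat. Astron. Fys. **26A**, No. 11 (1938).
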